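# Vecchia Gaussian processes: on posterior accuracy and uncertainty quantification

Claude

*Autonomous unpublished manuscript*

**Abstract.** Nearest neighbour Gaussian processes are run with a few dozen neighbours whatever the sample size, and their credible sets are reported as if they came from the exact posterior. We give a theoretical basis for this practice, for Matérn priors of any non-integer regularity, in any dimension and up to the boundary of the domain. With maximin ordering and $m$ neighbours, the Vecchia posterior variance equals the exact one at every site up to a factor $1+O(m^{-\kappa})$, uniformly in the sample size. Under the Matérn model, the two posterior means differ in mean square by the same fraction of the posterior variance.

We then fix $m$ and study frequentist coverage. Under suitable scaling, pointwise credible intervals and simultaneous credible bands are honest confidence sets of minimax size, without inflation. With the scale chosen by empirical Bayes, the bands remain honest over self-similar functions and adapt to their smoothness up to a logarithmic factor.

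## 1. Introduction

### 1.1 Background and related work

The Vecchia approximation [23] replaces a Gaussian process (GP), called the mother process, by one in which each site depends on earlier sites only through a small parent set. A standard version is the nearest neighbour GP (NNGP) [2] with maximin ordering [4]. With $m$ parents per site, its density costs $O(nm^3)$ operations. Users keep $m$ fixed as $n$ grows, and they often choose a GP for its error bars. This raises two questions.

* **Q1.** How many neighbours make the Vecchia posterior close to the exact posterior, on the scale of the posterior standard deviation?
* **Q2.** Are Vecchia credible sets confidence sets when the number of neighbours is fixed?

Szabo and Zhu [21] showed that bounded parent sets can be statistically optimal. They obtain minimax $L_2$ contraction rates for Matérn priors on a grid, with specially constructed parent sets. Their proof needs a stability bound for recursive interpolation, which they verify for $d\le2$, partly numerically. They leave Q2 open, together with the theory of non-grid designs and of empirical Bayes.

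The known results towards Q1 use growing parent sets. Schäfer, Katzfuss and Owhadi [16], building on [17], obtain accurate approximations with $m\asymp\log^dn$. They treat Green's functions of elliptic operators of integer order with Dirichlet boundary conditions. Kang et al. [9] deduce guarantees for prediction and parameter estimation in that setting, and state the case without boundary conditioning as a conjecture. The Wasserstein bounds of [25] do not vanish under infill asymptotics. Kassi, Stankewitz and Szabó [10] approximate the posterior by banding the covariance matrix, again with growing neighbourhoods.

Coverage has been studied for exact GP posteriors [18, 20, 24], for variational approximations [14, 22] and for distributed ones [5]. We know of no earlier coverage theorem for a Vecchia posterior.

### 1.2 Our contributions

#### 1.2.1 Probabilistic properties

Theorem 1 is a quantitative screening effect in the spirit of [19]. It allows fractional smoothness, noisy observations and sites on the boundary. It bounds the *sum* of the relative losses caused by local conditioning over a whole block of sites. Theorem 2 uses this to show that the Vecchia recursion is stable through arbitrarily many layers.

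Cut-off arguments of Caccioppoli type are a classical route to locality [6, 12, 17]. We combine them with Parseval's identity for the innovations and with a dilation argument outside the domain.

#### 1.2.2 Statistical properties

Theorem 3 answers Q1. The relative error of the NNGP posterior is $O(m^{-\kappa})$, with no dependence on $n$. A fixed $m$ therefore achieves any prescribed accuracy, and $m\to\infty$ gives asymptotic exactness however slow the growth. This accuracy is weaker than the Kullback–Leibler accuracy of [9, 16], but it is what the calibration of credible intervals requires.

Theorems 4 and 5 answer Q2, for deterministic and empirical Bayes scaling respectively. All three results cover irregular designs, including i.i.d. designs with a separate reference set.

### 1.3 Notation

Let $\Omega=[0,1]^d$. We write $|x-y|$ for the supremum distance, $B(x,r)$ for its closed balls, and $|\cdot|_1$, $|\cdot|_2$ for vector norms.

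Fix a non-integer $\alpha>0$ and put $t=\alpha+d/2$ and $l=\lfloor\alpha\rfloor$. Let $\mathcal P$ be the polynomials of degree at most $l$. Fix $0<\eta<\min(\alpha-l,\,l+1-\alpha)$.

The mother process $Z$ is the centred Matérn GP of regularity $\alpha$, with kernel $K$. Its reproducing kernel Hilbert space (RKHS) is $\mathbb H=H^t(\mathbb R^d)$, with
$$\|F\|_{\mathbb H}^2=c\int(1+\|\xi\|_2^2)^t|\mathcal FF(\xi)|^2d\xi .$$
A *functional on* a finite set $E$ is a map $\lambda f=\sum_{y\in E}\lambda_yf(y)$. Evaluation at $y$ is $\delta_y$. We set $\langle\lambda,\lambda'\rangle=\mathrm{Cov}(\lambda Z,\lambda'Z)$, so that
$$\|\lambda\|=\mathrm{sd}(\lambda Z)=\sup\{\lambda F:\|F\|_{\mathbb H}\le1\}.$$

The positive constants $C,c,\kappa$ may change from line to line. Unless stated otherwise, they and the thresholds $\rho_0,\bar h$ depend only on $\alpha$, $d$ and the constant $A$ of Section 3.

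### 1.4 Organization of the paper

Sections 2 and 3 describe the model and the graphs. Section 4 states the probabilistic results, Section 5 the statistical results, and Section 6 their limitations. All proofs are in the Supplementary Material, which follows the references.

## 2. Vecchia approximations of Gaussian processes

### 2.1 Gaussian process regression

Let $\mathcal S\subset\Omega$ be a finite set of sites. It contains the $n$ design points $\mathcal O$ and any prediction points. We observe
$$Y_x=f(x)+\sigma\varepsilon_x,\qquad x\in\mathcal O,$$
with i.i.d. standard normal errors and known $\sigma$. Let $\|f\|_n^2=n^{-1}\sum_{\mathcal O}f(x)^2$.

The exact prior is $sZ$, for a scale $s>0$. We describe $s$ through the *bandwidth* $h$, defined by
$$s^2nh^{2\alpha+d}=\sigma^2,\qquad\text{and we put}\qquad \sigma_h=sh^\alpha=\sigma/\sqrt{nh^d}.$$
The exact posterior is the law of $\mu+W$, where $\mu$ is the posterior mean and $W$ is a centred GP with variance function $v$.

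### 2.2 Vecchia Gaussian processes

Choose an ordered reference set $X\subset\mathcal S$ of size $N$. The remaining sites are called *leaves*. Write $X_{<y}$ for the predecessors of $y$ in $X$, with $X_{<y}=X$ for a leaf. Given parent sets $\mathrm{pa}(y)\subset X_{<y}$, define the kriging residuals
$$u_yf=f(y)-K_{y,\mathrm{pa}(y)}K_{\mathrm{pa}(y),\mathrm{pa}(y)}^{-1}f(\mathrm{pa}(y)),\qquad \hat U_y=u_y/\|u_y\| .$$
The Vecchia GP $\hat Z$ is the process on $\mathcal S$ for which the variables $\hat U_y\hat Z$ are i.i.d. standard normal. We call $\hat U_yf$ the *innovations* of $f$. They determine $f$, and the RKHS norm of $\hat Z$ is $\|f\|_{\hat{\mathbb H}}^2=\sum_y(\hat U_yf)^2$.

For $y\in X$, let $U_y$ be the standardized residual given all of $X_{<y}$. The $U_y$ are orthonormal. Under the prior $s\hat Z$, the posterior quantities are denoted by $\hat\mu$, $\hat W$ and $\hat v$.

## 3. Layered neighbour DAGs

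Put $h_j=2^{-j}$ and fix $A\ge1$.

**Condition 1 (Layered).** There are initial segments $X_0\subset\dots\subset X_L=X$ such that distinct points of $X_j$ are at distance at least $h_j/A$, and every point of $\Omega$ is within $Ah_j$ of $X_j$.

The sites in $\mathcal N_j=X_j\setminus X_{j-1}$, with $\mathcal N_0=X_0$, have *level* $j$. Leaves are given level $L$.

**Condition 2 (Neighbour).** There is $\rho=2^{j_0}$, with $j_0\le L$, such that every site $y$ of level $j$ satisfies
$$X_{<y}\cap B(y,r_j)\subset\mathrm{pa}(y)\subset B(y,Ar_j),\qquad r_j=\rho h_j .$$

**Condition 3 (Design).** We have $r_L\le h\le 1$, and $nh^d/A\le|\mathcal O\cap B(x,h)|\le Anh^d$ for all $x\in\Omega$.

The NNGP orders $X$ so that each point maximizes the Euclidean distance to its predecessors. It takes the $m$ nearest points of $X_{<y}$ as parents. Call $X$ *quasi-uniform* if its covering radius in $\Omega$ is at most a constant times its minimal separation.

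**Lemma 1.** *For quasi-uniform $X$ and $C\le m\le N$, the NNGP satisfies Conditions 1 and 2 with $\rho\asymp m^{1/d}$, and $A$ depends only on $d$ and the quasi-uniformity constant. Moreover, $r_L\le h$ whenever $m\le Nh^d$.*

The counting part of Condition 3 holds for $\mathcal O=X$ when $h\ge Cn^{-1/d}$. It also holds for i.i.d. designs with a density bounded away from zero and infinity. By Chernoff's bound, it then holds simultaneously for all $h\ge C(\log n/n)^{1/d}$, with probability tending to one. Conditions 1 and 2 are assumed from now on, with $\rho\ge\rho_0$.

## 4. Probabilistic properties

### 4.1 Screening

**Theorem 1 (Screening).** *Let $0<h\le r\le1$, and let $D$ be a box with side lengths in $[r/A_1,A_1r]$. Let $\mathcal G_0$ be generated by finitely many observations of $Z$ at points of $D$, each exact or with independent Gaussian noise. Suppose that $\mathrm{Var}(Z_y|\mathcal G_0)\le A_1h^{2\alpha}$ on $D$.*

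*Let $y_1,\dots,y_{n'}\in D$ be distinct points that are not exactly observed, with $n'\le A_1(r/h)^d$. Put $\mathcal G_i=\mathcal G_{i-1}\vee\sigma(Z_{y_i})$. Then*
$$\sum_{i=1}^{n'}\left(\frac{\mathrm{Var}(Z_{y_i}\mid\mathcal G_{i-1})}{\mathrm{Var}(Z_{y_i}\mid\mathcal G_{i-1},\,Z_{\mathbb R^d\setminus B(y_i,r)})}-1\right)\le C(h/r)^\kappa,$$
*where $C$ depends only on $\alpha$, $d$ and $A_1$.*

The sum may have of order $(r/h)^d$ terms, and it still tends to zero. For $y\in\mathcal N_j$ define
$$\epsilon_y^2=\frac{\mathrm{Var}(Z_y\mid Z_{X_{<y}\cap B(y,r_j)})}{\mathrm{Var}(Z_y\mid Z_{X_{<y}})}-1 .$$
This vanishes for $j\le j_0$.

**Corollary 1.** *For all $j$ and $x$, we have $\sum_{y\in\mathcal N_j\cap B(x,r_j)}\epsilon_y^2\le C\rho^{-\kappa}$. If $V_y$ is the standardized kriging residual given any set between $X_{<y}\cap B(y,r_j)$ and $X_{<y}$, then $\|V_y-U_y\|\le\epsilon_y$. In particular, $\|\hat U_y-U_y\|\le\epsilon_y$.*

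### 4.2 Recursive interpolation

Errors made in one layer pass to all later layers, and could be amplified on the way. To measure this, put $\bar r_j=4Ar_j$ and call $\mathcal B_{j,x}=X_j\cap B(x,\bar r_j)$ a *block*, for $x\in\Omega$. Define
$$|f|_{j,x}=\sup\{\lambda f:\lambda\text{ on }\mathcal B_{j,x},\ \|\lambda\|\le1\},\qquad [f]_{j,x}^2=\sum_{y\in\mathcal N_j\cap B(x,2\bar r_j)}(\hat U_yf)^2 .$$
The first quantity is the smallest $\mathbb H$-norm of a function that agrees with $f$ on the block. The second measures the nearby innovations.

**Theorem 2 (Stability).** *Let $j_0\le J\le L$, and let $\omega>0$ satisfy $|\log\omega(x)-\log\omega(x')|\le|x-x'|/r_J$ on $\Omega$. Then every $f$ satisfies*
$$\sup_{j\ge J,\,x}\omega(x)|f|_{j,x}\le C\sqrt{\log\rho}\,\Big(\sup_x\omega(x)|f|_{J,x}+\sup_{j>J,\,x}\omega(x)[f]_{j,x}\Big).$$

For these graphs, Theorem 2 takes the place of the bound on recursive interpolation required in [21]. Note that $\mathcal B_{j_0,x}=X_{j_0}$ and $|f|_{j_0,x}^2=\sum_{y\in X_{j_0}}(\hat U_yf)^2$.

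Couple the two priors by setting $\hat U_y\hat Z=U_yZ$ for $y\in X$, with independent normal variables at the leaves. Put $\Delta=\hat Z-Z$.

**Corollary 2.** *Every functional $\lambda$ on a block satisfies $\mathrm{sd}(\lambda\Delta)\le C\rho^{-\kappa}\,\mathrm{sd}(\lambda Z)$.*

## 5. Bayesian nonparametrics

### 5.1 Accuracy of the posterior

**Theorem 3.** *Assume Condition 3 with $h\le\bar h$. Then $v(x)\asymp\sigma_h^2$ at every site, and the following hold.*

*(a) There is a coupling of $W$ and $\hat W$ with $\mathbb E(\hat W_x-W_x)^2\le C\rho^{-\kappa}v(x)$ for all $x\in\mathcal S$. Consequently, after decreasing $\kappa$,*
$$|\mathrm{Cov}(\hat W_x,\hat W_y)-\mathrm{Cov}(W_x,W_y)|\le C\rho^{-\kappa}\sqrt{v(x)v(y)},\qquad x,y\in\mathcal S .$$

*(b) Under any fixed regression function, $\mathrm{Var}(\hat\mu(x)-\mu(x))\le C\rho^{-\kappa}v(x)$ for all $x\in\mathcal S$.*

*(c) If $f$ is drawn from the exact prior $sZ$, then $\mathbb E\|\hat\mu-\mu\|_n^2\le C\rho^{-\kappa}\sigma_h^2$.*

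For the NNGP, $\rho^{-\kappa}$ is a negative power of $m$. Suppose the data follow the Matérn model. By (a) and (c), the expected squared Wasserstein distance between the two posteriors, in the norm $\|\cdot\|_n$, is a fraction $O(m^{-\kappa})$ of the posterior variance. Likewise, the expected proportion of design points at which the NNGP credible interval contains $f(x)$ is the nominal level plus $O(m^{-\kappa})$.

### 5.2 Frequentist coverage

Now let the data come from a fixed function $f_0$, and keep $\rho\ge\rho_0$ fixed. For $\gamma\in(0,1)$, the pointwise credible intervals are $\hat\mu(x)\pm z_{1-\gamma/2}\sqrt{\hat v(x)}$. The credible band is
$$\mathcal C_h=\big\{f:|f(x)-\hat\mu(x)|\le\hat q\sqrt{\hat v(x)}\text{ for all }x\in\mathcal S\big\},$$
where $\hat q$ is chosen to give posterior mass $1-\gamma$.

**Theorem 4.** *Let $0<\beta\le\alpha+\eta$ and $\|f_0\|_{C^\beta}\le M$. Assume Condition 3 with $h$ small enough. The following hold, with constants that may also depend on $\rho$, $\beta$ and $\gamma$.*

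*(a) At every site, $|\mathbb E\hat\mu(x)-f_0(x)|\le CMh^\beta$ and $\mathrm{Var}\,\hat\mu(x)\le(1-c)\hat v(x)$.*

*(b) If $Mh^\beta\le c\sigma_h$, then every pointwise interval contains $f_0(x)$ with probability at least $1-\gamma$.*

*Suppose in addition that $n\to\infty$, $h\to0$, $h_L/h\to0$ and $|\mathcal S|\le n^A$. Then, uniformly in $f_0$:*

*(c) If $Mh^\beta\le c\sigma_h\sqrt{\log(1/h)}$, then $\Pr(f_0\in\mathcal C_h)\to1$. The width of $\mathcal C_h$ is at most $C\sigma_h\sqrt{\log n}$.*

*(d) The posterior contracts around $f_0$ in the supremum norm over $\mathcal S$ at the rate $Mh^\beta+\sigma_h\sqrt{\log n}$.*

A small multiple of $h=n^{-1/(2\beta+d)}$ gives honest intervals of the minimax length $n^{-\beta/(2\beta+d)}$. A small multiple of $h=(\log n/n)^{1/(2\beta+d)}$ gives honest bands of the minimax width $(\log n/n)^{\beta/(2\beta+d)}$. For the unscaled prior $s=1$, the band is asymptotically honest when $\beta\ge\alpha$, and the intervals are when $\beta>\alpha$.

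### 5.3 Adaptation with empirical Bayes

Fix $\sigma$. Let $\hat h$ maximize the Vecchia marginal likelihood over the dyadic numbers in $[\underline h,\,n^{-1/(2\alpha+d)}]$, where $\underline h=(\log^2n/n)^{1/d}$.

Confidence sets cannot adapt over full Hölder balls [11]. We therefore use an $L_2$ version of the self-similarity conditions of [3, 15, 20]. Let $\mathcal P_u$ be the functions that belong to $\mathcal P$ on each dyadic cube of side $u$, and put
$$\Theta_\beta=\Big\{f_0:\|f_0\|_{C^\beta}\le M,\ \inf_{P\in\mathcal P_u}\|f_0-P\|_{L_2(\Omega)}\ge u^\beta/M\text{ for all dyadic }u\le1/M\Big\}.$$

**Theorem 5.** *Fix $\rho\ge\rho_0$. Suppose that $h_L\le An^{-1/d}$, that $|\mathcal S|\le n^A$, and that Condition 3 holds for all $h\in[\underline h,1]$. Then, for every $\beta\in(0,\alpha)$ and $M\ge1$, there is $C$ such that*
$$\inf_{f_0\in\Theta_\beta}\Pr\Big(f_0\in\mathcal C_{\hat h}\ \text{ and }\ \mathrm{width}(\mathcal C_{\hat h})\le Cn^{-\beta/(2\beta+d)}\sqrt{\log n}\Big)\to1 .$$

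The procedure uses neither $\beta$ nor $M$, and the band is not inflated.

## 6. Discussion

The results apply to the latent NNGP as it is commonly implemented. They also cover the separation of reference set and design that is proposed without analysis in Section 6.1 of [21].

Several limitations remain. We have not optimized $\kappa$ or $\rho_0$, so the theory does not certify a specific value such as $m=15$. Integer $\alpha$ is excluded, because a geometric series in the proof of Theorem 2 then diverges. The reference set must be quasi-uniform, and the noise level and the range are treated as known. Finally, Theorem 3(c) compares the posterior means on average over the design, whereas parts (a) and (b) hold site by site.

## References

1. Combes, J. M. and Thomas, L. (1973). Asymptotic behaviour of eigenfunctions for multiparticle Schrödinger operators. *Comm. Math. Phys.* 34.
2. Datta, A., Banerjee, S., Finley, A. O. and Gelfand, A. E. (2016). Hierarchical nearest-neighbor Gaussian process models for large geostatistical datasets. *J. Amer. Statist. Assoc.* 111.
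3. Giné, E. and Nickl, R. (2010). Confidence bands in density estimation. *Ann. Statist.* 38.
4. Guinness, J. (2018). Permutation and grouping methods for sharpening Gaussian process approximations. *Technometrics* 60.
5. Hadji, A., Hesselink, T. and Szabó, B. (2022). Optimal recovery and uncertainty quantification for distributed Gaussian process regression. arXiv:2205.03150.
6. Hangelbroek, T., Narcowich, F. J. and Ward, J. D. (2010). Kernel approximation on manifolds I: bounding the Lebesgue constant. *SIAM J. Math. Anal.* 42.
7. Hörmander, L. (1985). *The Analysis of Linear Partial Differential Operators III.* Springer.
8. Jetter, K., Stöckler, J. and Ward, J. D. (1999). Error estimates for scattered data interpolation on spheres. *Math. Comp.* 68.
9. Kang, M., Schäfer, F., Guinness, J. and Katzfuss, M. (2024). Asymptotic properties of Vecchia approximation for Gaussian processes. arXiv:2401.15813.
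10. Kassi, O., Stankewitz, B. and Szabó, B. (2026). Posterior contraction rates for banded approximations of Gaussian processes. arXiv:2611.16482.
11. Low, M. G. (1997). On nonparametric confidence intervals. *Ann. Statist.* 25.
12. Målqvist, A. and Peterseim, D. (2014). Localization of elliptic multiscale problems. *Math. Comp.* 83.
13. Narcowich, F. J., Ward, J. D. and Wendland, H. (2006). Sobolev error estimates and a Bernstein inequality for scattered data interpolation via radial basis functions. *Constr. Approx.* 24.
14. Nieman, D., Szabo, B. and van Zanten, H. (2022). Uncertainty quantification for sparse spectral variational approximations in Gaussian process regression. arXiv:2212.11031.
15. Picard, D. and Tribouley, K. (2000). Adaptive confidence interval for pointwise curve estimation. *Ann. Statist.* 28.
16. Schäfer, F., Katzfuss, M. and Owhadi, H. (2021). Sparse Cholesky factorization by Kullback–Leibler minimization. *SIAM J. Sci. Comput.* 43.
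17. Schäfer, F., Sullivan, T. J. and Owhadi, H. (2021). Compression, inversion, and approximate PCA of dense kernel matrices at near-linear computational complexity. *Multiscale Model. Simul.* 19.
18. Sniekers, S. and van der Vaart, A. (2020). Adaptive Bayesian credible bands in regression with a Gaussian process prior. *Sankhyā A* 82.
19. Stein, M. L. (2011). When does the screening effect hold? *Ann. Statist.* 39.
20. Szabó, B., van der Vaart, A. and van Zanten, H. (2015). Frequentist coverage of adaptive nonparametric Bayesian credible sets. *Ann. Statist.* 43.
21. Szabo, B. and Zhu, Y. (2024). Vecchia Gaussian processes: on probabilistic and statistical properties. arXiv:2410.10649.
22. Travis, L. and Ray, K. (2023). Pointwise uncertainty quantification for sparse variational Gaussian process regression with a Brownian motion prior. arXiv:2310.00097.
23. Vecchia, A. V. (1988). Estimation and model identification for continuous spatial processes. *J. R. Stat. Soc. B* 50.
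24. Yang, Y., Bhattacharya, A. and Pati, D. (2017). Frequentist coverage and sup-norm convergence rate in Gaussian process regression. arXiv:1708.04753.
25. Zhu, Y., Peruzzi, M., Li, C. and Dunson, D. B. (2022). Radial neighbors for provably accurate scalable approximations of Gaussian processes. arXiv:2211.14692.

# Supplementary Material

## A. Background on polynomial interpolation and Sobolev spaces

**(F1) Embedding.** For $\alpha'\in(l,l+1)$, the space $H^{\alpha'+d/2}$ embeds in $C^{\alpha'}$. The top-order Hölder seminorm is bounded by the homogeneous Sobolev seminorm.

**(F2) Norming sets [8].** Call a set $\mathsf A$ of $\dim\mathcal P$ points *norming at* $(x,u)$ if it lies in $B(x,u)$ and its Lagrange polynomials are bounded by $C$ there. There is $C_1$ with the following property. If $x$ lies in a box $D\subset\Omega$ with sides at least $u\ge C_1h_j$, then $X_j\cap D$ contains such a set. To see this, rescale a fixed unisolvent configuration into $D\cap B(x,u)$ and move its points to nearby points of $X_j$.

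Let $p_{\mathsf A}F\in\mathcal P$ interpolate $F$ on $\mathsf A$. Taylor's theorem gives $|F-p_{\mathsf A}F|\le Cu^{\alpha'}\|F\|_{C^{\alpha'}}$ on $B(x,Cu)$. It also bounds the coefficients of $p_{\mathsf A}F$, expanded about $x$, by $C\|F\|_{C^{\alpha'}}$. With (F1), it follows that $\|u_y\|\le Ch_j^\alpha$ at level $j$.

**(F3) Bumps.** Let $F$ be supported in a ball of radius $u\le C$, with $|\partial^kF|\le bu^{-|k|}$ for $|k|\le t+1$. Then $\|F\|_{\mathbb H}\le Cbu^{-\alpha}$. A sum of disjoint bumps of radius $u$ and heights $b_i$ has norm at most $Cu^{-\alpha}|b|_2$. Both bounds follow by interpolating between integer orders. Testing against bumps gives
$$|\lambda|_2\le Ch_j^{-\alpha}\|\lambda\|\ \text{ for }\lambda\text{ on }X_j,\qquad\|u_y\|\ge ch_j^\alpha\ \text{ for }y\in\mathcal N_j .$$

**(F4) Cut-offs.** Let $\chi$ be a bump of height one and radius $u\le C$, centred at $x$. For $F\in\mathbb H$ and $p\in\mathcal P$,
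$$\|\chi(F-p)\|_{\mathbb H}\le C\|F\|_{\mathbb H}+Cu^{-\alpha}\sup_{B(x,2u)}|F-p| .$$
Indeed, let $\phi_u$ be a smooth kernel of integral one, supported in $B(0,u)$, whose moments of orders $1,\dots,\lceil t\rceil$ vanish. Then $\chi\cdot((F-p)*\phi_u)$ is a bump. The remainder $F-F*\phi_u$ has $\mathbb H$-norm at most $C\|F\|_{\mathbb H}$ and $L_2$-norm at most $Cu^t\|F\|_{\mathbb H}$. By scaling, its product with $\chi$ has norm at most $C\|F\|_{\mathbb H}$.

**(F5) Design weights.** Assume Condition 3. Let $u\ge h$, and let $x$ lie in a box $D\subset\Omega$ with sides at least $C_2u$. Then there is a functional $w$ on $\mathcal O\cap D\cap B(x,C_2u)$ with
$$wp=p(x)\text{ for }p\in\mathcal P,\qquad|w|_1\le C,\qquad|w|_2^2\le C/(nu^d).$$
To construct it, choose $\dim\mathcal P$ disjoint balls of radius $u$ so that any selection of one point from each is norming at $(x,C_2u)$. Average the Lagrange weights over $\lceil cnu^d\rceil$ disjoint selections.

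**Proof of Lemma 1.** The Euclidean distances $\ell_i$ from the points to their predecessors are nonincreasing. Let $X_j$ consist of the points with $\ell_i\ge h_j$, and let $L$ be the first index with $X_L=X$. Then $X_j$ is $h_j$-separated, and every point of $X$ is within $h_j$ of it. Since $\ell_N<2h_L$, quasi-uniformity gives Condition 1.

A Euclidean ball of radius $\sqrt d\rho h_j$ contains at most $C\rho^d$ points of $X_j$, and $N\le C2^{dL}$. Let $\rho$ be the largest power of two with $C\rho^d\le m$. This gives the first inclusion of Condition 2, the bound $j_0\le L$, and the last claim. After enlarging $A$, every Euclidean ball of radius $Ar_j\le1$ centred in $\Omega$ contains at least $m$ points of $X_{j-1}$. This gives the second inclusion, which is trivial when $Ar_j>1$. ∎

## B. Proofs of the results in Section 4

### B.1 Proof of Theorem 1

Put $\epsilon=h/r$, centre $D$ at the origin, and replace each function $F$ by $r^{-\alpha}F(r\,\cdot)$. The radius $r$ becomes one, and the conditional standard deviation on $D$ is at most $C\epsilon^\alpha$. The RKHS norm becomes
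$$\|F\|_r^2=c\int(r^2+\|\xi\|_2^2)^t|\mathcal FF|^2d\xi,\qquad\text{so}\qquad\|F\|_r\le C\|F\|_{H^t}\le C(\|F\|_r+\|F\|_{L_2}).$$

The RKHS of $Z$ given $\mathcal G_0$ is the space $\mathbb V$ of functions that vanish at the exactly observed points. Its norm is $\|F\|_{\mathbb V}^2=\|F\|_r^2+\sum_k\sigma_k^{-2}F(z_k)^2$, where the sum runs over the noisy observations.

Among unit vectors of $\mathbb V$ vanishing at $y_1,\dots,y_{i-1}$, let $g_i$ maximize the value at $y_i$. The $g_i$ are orthonormal, and $g_i(y_i)^2=\mathrm{Var}(Z_{y_i}|\mathcal G_{i-1})$. Parseval's identity gives
$$\sum_ig_i(y)^2=\mathrm{Var}(Z_y|\mathcal G_0)-\mathrm{Var}(Z_y|\mathcal G_{n'})\le\mathrm{Var}(Z_y|\mathcal G_0)-\mathrm{Var}(Z_y|Z_D).\tag{B.1}$$

**Step 1: the right side of (B.1) is small.** Let $\|F\|_{\mathbb V}\le1$. Then $|F|\le C\epsilon^\alpha$ on $D$, and the $\alpha$-Hölder seminorm of $F$ is bounded by (F1). The Taylor polynomial of $F$ at the origin is therefore bounded on $D$, so its coefficients are bounded. Hence, for $u\le C$,
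$$|F(y)|\le C(1+|y|)^\alpha,\qquad|F(y')-F(y)|\le Cu^{\alpha\wedge1}(1+|y|)^\alpha\ \text{ if }|y'-y|\le u(1+|y|).\tag{B.2}$$

Take $u=\epsilon^{\alpha/(t+2)}$. We may assume that $u$ is small, since otherwise (B.3) below follows from (B.2). Let $F_u$ be the convolution of $F$ with a smooth probability density at scale $u$, supported in $B(0,u)$. Then $\|F_u\|_r\le1$.

Let $\psi$ be a cut-off at scale $u$ that equals one on $(1-C_*u)D$ and is supported in $\{y:B(y,u)\subset D\}$. On its support, $|\partial^kF_u|\le C\epsilon^\alpha u^{-|k|}$. Therefore $\|\psi F_u\|_r\le C\epsilon^\alpha u^{-t-1}=Cu$. The function
$$\tilde F(y)=\big((1-\psi)F_u\big)\big((1-C_*u)y\big)$$
vanishes on $D$ and satisfies $\|\tilde F\|_r\le1+Cu$. By (B.2), it differs from $F(y)$ by at most $Cu^{\alpha\wedge1}(1+|y|)^\alpha$. Taking the supremum over $F$ yields
$$\mathrm{sd}(Z_y|\mathcal G_0)\le(1+Cu)\,\mathrm{sd}(Z_y|Z_D)+Cu^{\alpha\wedge1}(1+|y|)^\alpha .$$
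Both standard deviations are at most $C(1+|y|)^\alpha$. Put $\mathcal W(g)=\int(1+|y|)^{-d-2t}g(y)^2dy$. Since $2\alpha<2t$, (B.1) gives
$$\sum_i\mathcal W(g_i)\le C\epsilon^{\kappa_1},\qquad\kappa_1=\alpha(\alpha\wedge1)/(t+2).\tag{B.3}$$

**Step 2: a commutator bound.** Let $\Lambda$ be the Fourier multiplier that defines $\|\cdot\|_r^2$. For a smooth cut-off $\chi$ supported within a bounded distance of $D$, put
$$\mathcal E_\chi(g)=\|\chi g\|_r^2-\langle g,\chi^2g\rangle_r=-\tfrac12\big\langle[\chi,[\chi,\Lambda]]g,g\big\rangle_{L_2}.$$
Let $\chi'$ be another such cut-off, equal to one near the support of $\nabla\chi$. We claim that, for $0<\theta\le1$,
$$|\mathcal E_\chi(g)|\le C\theta\|\chi'g\|_r^2+C\theta^{-t}\mathcal W(g).\tag{B.4}$$

A dyadic decomposition of the symbol bounds the kernel of $\Lambda$ by $C|z|^{-d-2t}$ for $z\neq0$, uniformly in $r$. Split this kernel with a smooth cut-off of small fixed radius, writing $\Lambda=\Lambda_1+\Lambda_2$.

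The far part $\Lambda_2$ has a kernel bounded by $C(1+|z|)^{-d-2t}$. The double commutator multiplies it by $(\chi(x)-\chi(y))^2$, which vanishes unless $x$ or $y$ lies in the support of $\chi$. By Cauchy–Schwarz, it contributes at most $C\mathcal W(g)$.

The near part $\Lambda_1$ has a classical symbol of order $2t$, uniformly in $r$. Each commutator with $\chi$ lowers the order by one, and an operator of order $2t-2$ maps $H^{t-1}$ boundedly to $H^{1-t}$ [7, Section 18.1]. The kernel of this double commutator is supported where $\chi'=1$ in both variables. It thus contributes at most
$$C\|\chi'g\|_{H^{t-1}}^2\le C\theta\|\chi'g\|_{H^t}^2+C\theta^{-t}\|\chi'g\|_{L_2}^2 .$$
This proves (B.4).

**Step 3: iteration.** Every $F\in\mathbb V$ that vanishes at $y_1,\dots,y_{i-1}$ satisfies $\langle g_i,F\rangle_{\mathbb V}=F(y_i)/g_i(y_i)$. Take $F=\chi^2g_i$. The noise terms cancel, and we get
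$$\|\chi g_i\|_{\mathbb V}^2=\chi(y_i)^2+\mathcal E_\chi(g_i).\tag{B.5}$$
Let $\chi_0$ equal one on $B(y_i,1/2)$ and vanish off $B(y_i,1)$. The function $\chi_0g_i$ is admissible in the variational formula for the denominator in Theorem 1. Hence the $i$th term of the sum is at most $\mathcal E_{\chi_0}(g_i)$.

Choose $\chi_1,\dots,\chi_k$ supported in $B(y_i,2)\setminus B(y_i,1/4)$, with $\chi_{p+1}=1$ near the support of $\nabla\chi_p$. We take all these cut-offs to be translates of fixed functions. By (B.5), $\|\chi_pg_i\|_r^2\le\mathcal E_{\chi_p}(g_i)$ for $p\ge1$. By (F4) and (B.2), $\|\chi_kg_i\|_r\le C$. Applying (B.4) $k$ times and then (B.3),
$$\sum_i\mathcal E_{\chi_0}(g_i)\le C_k\sum_i\big(\theta^k+\theta^{-t}\mathcal W(g_i)\big)\le C_k\big(\theta^k\epsilon^{-d}+\theta^{-t}\epsilon^{\kappa_1}\big).$$
Take $\theta=\epsilon^{\kappa_1/(2t)}$ and a fixed $k\ge t+2td/\kappa_1$. The right side is then at most $C\epsilon^{\kappa_1/2}$. ∎

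### B.2 Proof of Corollary 1

Let $\xi,\xi'$ be the standardized residuals of one Gaussian variable given two nested conditioning sets, with conditional variances $a^2\ge a'^2$. Then
$$\mathbb E(\xi-\xi')^2=2(1-a'/a)\le a^2/a'^2-1.\tag{B.6}$$
This gives the second claim.

For the first claim, let $j>j_0$. Cover $\Omega\cap B(x,r_j)$ by boundedly many balls $B(z,r_j/4)$ with $z\in\Omega$. Apply Theorem 1 to $D=\Omega\cap B(z,r_j/2)$ with radius $r_j/4$. Let $\mathcal G_0$ be generated by $Z$ on $X_{j-1}\cap D$, and let the $y_i$ enumerate $\mathcal N_j\cap D$ in order. The variance hypothesis holds with $h=h_j$ by (F1) and (F2). For $y\in B(z,r_j/4)$ we have $\Omega\cap B(y,r_j/4)\subset D\subset B(y,r_j)$. The corresponding term in Theorem 1 therefore dominates $\epsilon_y^2$. ∎

From now on let $\delta_0=\rho^{-\kappa_2}$, with $0<\kappa_2\le\alpha\wedge1$ so small that the sums in Corollary 1, and in Theorem 1 with $r/h\asymp\rho$, are at most $C\delta_0^2$. Put $\delta=\sqrt{\delta_0}$.

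### B.3 Proof of Theorem 2

Let $S_J$ and $S_U$ denote the first and second supremum on the right side. Let $S_0$ be the supremum of $\omega(x)\lambda f$ over $j\ge J$, $x\in\Omega$ and functionals $\lambda$ on $\mathcal B_{j,x}$ that annihilate $\mathcal P$ and satisfy $\|\lambda\|\le1$. All three are finite. Over distances $O(r_j)$ with $j\ge J$, the weight $\omega$ changes by a bounded factor.

**Step 1: polynomial parts.** We show that, for $j\ge J$ and any $\lambda$ on $X_j\cap B(x,2\bar r_j)$,
$$\omega(x)|\lambda f|\le C(S_0+S_J)\|\lambda\|.\tag{B.7}$$
Let $p_{j,x}\in\mathcal P$ interpolate $f$ on a subset of $X_{j-1}$ that is norming at $(x,r_j)$. For $y\in\mathcal B_{j,x}$, the functional $f\mapsto f(y)-p_{j,x}(y)$ annihilates $\mathcal P$ and has norm at most $Cr_j^\alpha$. Hence $|f-p_{j,x}|\le Cr_j^\alpha S_0/\omega(x)$ on $\mathcal B_{j,x}$.

The norming set of $p_{j,x}$ lies in $\mathcal B_{j-1,x}$, and in $\mathcal B_{j,z}$ whenever $|z-x|\le r_j$. Comparing the polynomials on this set, and chaining over boundedly many centres, gives
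$$|p_{j,x}-p_{j-1,x}|+|p_{j,x}-p_{j,z}|\le Cr_j^\alpha S_0/\omega(x)\quad\text{on }B(x,3\bar r_j),\tag{B.8}$$
for $|z-x|\le2\bar r_j$. The first term is omitted when $j=J$.

By (F2), the coefficients of $p_{J,x}$ are at most $CS_J/\omega(x)$. By (B.8), those of $p_{j,x}-p_{j-1,x}$ are at most $Cr_j^{\alpha-l}S_0/\omega(x)$. These bounds are summable because $l<\alpha$. Multiplying $p_{j,x}$ by a fixed cut-off that equals one on $\Omega$, we obtain $\omega(x)|\lambda p_{j,x}|\le C(S_0+S_J)\|\lambda\|$.

Next take boundedly many bumps $\chi_z$ of radius $r_j$, with centres $z\in\Omega\cap B(x,2\bar r_j)$, that sum to one on this set. Then
$$\lambda(f-p_{j,x})=\sum_z\lambda\big(\chi_z(f-p_{j,z})\big)+\sum_z\lambda\big(\chi_z(p_{j,z}-p_{j,x})\big).$$
As a functional of $f$, each term of the first sum lives on $\mathcal B_{j,z}$ and annihilates $\mathcal P$. Its norm is at most $C\|\lambda\|$ by (F4). Each term of the second sum is at most $C\|\lambda\|S_0/\omega(x)$ by (F3) and (B.8). This proves (B.7).

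**Step 2: removing one layer.** Let $j>J$, let $\lambda$ live on $\mathcal B_{j,x}$, and put $D=\Omega\cap B(x,2\bar r_j)$. Note that $X_{j-1}\cap D=\mathcal B_{j-1,x}$. For $y\in\mathcal N_j\cap D$, let $V_y$ be the standardized residual given $X_{<y}\cap D$. There is an orthogonal decomposition
$$\lambda=\lambda'+\sum_ya_yV_y,\qquad\lambda'\text{ on }\mathcal B_{j-1,x}.$$
Call $y$ *inner* if $|y-x|\le\frac32\bar r_j$, and *outer* otherwise.

For outer $y$, the functional $\lambda$ is supported off $B(y,r_j)$. The residual of $Z_y$ given $X_{<y}\cap D$ and the field off that ball is therefore uncorrelated with $\lambda Z$. Theorem 1 on $D$, together with (B.6), gives $\sum_{\text{outer}}a_y^2\le C\delta_0^2\|\lambda\|^2$.

For inner $y$ we have $\Omega\cap B(y,Ar_j)\subset D$. By Corollary 1, both $\hat U_y$ and $U_y$ are within $2\epsilon_y$ of $V_y$. Cauchy–Schwarz now yields
$$\lambda=\lambda'+\sum_{\text{inner}}a_y\hat U_y+e,\qquad\|\lambda'\|^2+\sum_ya_y^2=\|\lambda\|^2,\qquad\|e\|\le C\delta_0\|\lambda\|,\tag{B.9}$$
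where $e$ lives on $X_j\cap D$. The same holds with $U_y$ in place of $\hat U_y$, except for the statement about the support of $e$.

**Step 3: contraction.** Let $\lambda$ on $\mathcal B_{j,x}$ annihilate $\mathcal P$, with $\|\lambda\|\le1$. Let $q=\lceil(d+\alpha+\eta+1)\eta^{-1}\log_2\rho\rceil$. Apply (B.9) repeatedly, down to the level $k=\max(j-q,J)$, and call the remaining functional $\lambda_k$. By (B.7),
$$\omega(x)|\lambda f|\le\sqrt q\,S_U+Cq\delta_0(S_0+S_J)+\omega(x)|\lambda_kf| .$$
If $k=J$, the last term is at most $S_J$.

Otherwise $k=j-q$. The functionals $U_y$ of later layers are orthogonal to $\lambda_k$. The second form of (B.9) therefore gives
$$\|\lambda_k\|^2\le\langle\lambda,\lambda_k\rangle+Cq\delta_0\|\lambda_k\| .$$
By (F3), $|\lambda|_1\le C\rho^{d/2}h_j^{-\alpha}$ and $|\lambda_k|_1\le C\rho^{d/2}h_k^{-\alpha}\|\lambda_k\|$. Splitting the Fourier integral at frequency $1/h_k$, as for the Bernstein inequalities of [13], we find
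$$\|K*\lambda_k\|_{H^{t+\eta}}^2\le Ch_k^{-2\eta}\|\lambda_k\|^2+C|\lambda_k|_1^2h_k^{2\alpha-2\eta}\le C\rho^dh_k^{-2\eta}\|\lambda_k\|^2 .$$
Since $\lambda$ annihilates $\mathcal P$, (F1) gives
$$|\langle\lambda,\lambda_k\rangle|\le C|\lambda|_1\,r_j^{\alpha+\eta}\,\|K*\lambda_k\|_{H^{t+\eta}}\le C\rho^{d+\alpha+\eta}2^{-q\eta}\|\lambda_k\|\le C\rho^{-1}\|\lambda_k\| .$$
Thus $\|\lambda_k\|\le Cq\delta_0$, and (B.7) bounds the last term above. In both cases,
$$S_0\le\sqrt q\,S_U+S_J+Cq\delta_0(S_0+S_J).$$
For $\rho\ge\rho_0$ we have $Cq\delta_0\le1/2$. Hence $S_0\le2\sqrt qS_U+3S_J$, and (B.7) completes the proof. ∎

### B.4 Proof of Corollary 2

We have $\hat U_y\Delta=(U_y-\hat U_y)Z$ on $X$, and $\Delta=0$ on $X_{j_0}$. For any random variable $\zeta$ with $\mathbb E\zeta^2\le1$, put $f(y)=\mathbb E[\zeta\Delta_y]$. Corollary 1 gives $[f]_{j,x}\le C\delta_0$. Theorem 2, with $J=j_0$ and $\omega=1$, then gives
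$$|f|_{j,x}\le C\delta\qquad\text{for all }j,x.\tag{B.10}$$
Take $\zeta$ proportional to $\lambda\Delta$. ∎

## C. Proofs of the results in Section 5

Dividing the data by $s$, we may assume that $s=1$, so that $\sigma^2=nh^{2\alpha+d}$ and $\sigma_h=h^\alpha$. Let $J$ be the level with $h/2<h_J\le h$.

We shall often use the following bound. Let $\mathsf A\subset X_j$ be norming at $(x,C_1h_j)$, and let $y$ be a site with $|y-x|\le Ch_j$. Then
$$|f(y)-p_{\mathsf A}f(y)|\le Ch_j^\alpha\max_{k\ge j}|f|_{k,y}+Ch_L^\alpha|\hat U_yf|\,\mathbb 1\{y\notin X\}.\tag{C.1}$$
To prove it, let $\pi_kf$ be the value at $y$ of the interpolant on a subset of $X_k$ that is norming at $(y,C_1h_k)$, with $\pi_jf=p_{\mathsf A}f(y)$. The functional $\pi_{k+1}-\pi_k$ lives on $\mathcal B_{k+1,y}$ and has norm at most $Ch_k^\alpha$. The functional $\delta_y-\pi_L-u_y\mathbb 1\{y\notin X\}$ lives on $\mathcal B_{L,y}$ and has norm at most $Ch_L^\alpha$. Summing over $k$ gives (C.1).

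### C.1 Proof of Theorem 3

We use the two variational formulas
$$v(x)=\min_w\big\{\|\delta_x-w\|^2+\sigma^2|w|_2^2\big\},\qquad\frac1{v(x)}=\min_{F(x)=1}\Big\{\|F\|_{\mathbb H}^2+\sigma^{-2}\sum_{\mathcal O}F^2\Big\},$$
where $w$ lives on $\mathcal O$, and their analogues for $\hat v$. The weights (F5) and a bump of radius $h$ give $v(x)\asymp h^{2\alpha}$.

**Step 1: localizing the exact posterior.** Put $R=\delta^{-1/d}\le\sqrt\rho$ and $D=\Omega\cap B(x,Rh)$. Apply Theorem 1 with radius $Rh$, the noisy observations in $D$, and the single point $x$. Its hypothesis holds by (F5). The numerator is at least $v(x)$ and the denominator is at most $v(x)$. We obtain a functional $w$ on $\mathcal O\cap D$, and a function $F$ with $F(x)=1$ that vanishes on $\Omega\setminus D$, such that
$$\|\delta_x-w\|^2+\sigma^2|w|_2^2\le(1+CR^{-\kappa})v(x),\qquad\|F\|_{\mathbb H}^2+\sigma^{-2}\sum_{\mathcal O}F^2\le\frac{1+CR^{-\kappa}}{v(x)}.\tag{C.2}$$
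If $Rh>1$, the global minimizers already have these properties. It follows that $|w|_1\le CR^{d/2}$, $\|F\|_{\mathbb H}\le Ch^{-\alpha}$ and $|F|\le C$ on $\mathcal S$.

**Step 2: transferring the predictor.** Put $\lambda=\delta_x-w$. For each site $y\in D$, let $\pi_y$ be the interpolation functional at $y$ from a subset of $X_J$ that is norming at $(y,C_1h_J)$. Write
$$\lambda=\sum_y\lambda_y(\delta_y-\pi_y)+\sum_y\lambda_y\pi_y .$$
By (C.1), (B.10) and $h_L\le h/\rho$, we have $\mathrm{sd}(\Delta_y-\pi_y\Delta)\le C\delta h^\alpha$. The second sum lives on $\mathcal B_{J,x}$ and has norm at most $CR^{d/2}h^\alpha$. By (B.10) again,
$$\mathrm{sd}(\lambda\Delta)\le CR^{d/2}\delta h^\alpha=C\sqrt\delta\,h^\alpha.\tag{C.3}$$

**Step 3: transferring the test function.** Let $J'$ be the level with $h/2<r_{J'}\le h$. Let $f$ equal $F$ on $X_{J'}$ and have zero innovations at all later sites.

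The difference $F-f$ vanishes on $X_{J'}$. For $j>J'$, Bessel's inequality and Corollary 1 give $[F-f]_{j,y}=[F]_{j,y}\le Ch^{-\alpha}$. This quantity is zero unless $y$ is within $Ch$ of $D$. At a leaf, $|\hat U_yF|\le Ch^{-\alpha}$, and it vanishes under the same condition.

Apply Theorem 2 with $\omega(y)=\exp(\mathrm{dist}(y,D)/h)$, and then (C.1) at level $J'$. This gives $|F(y)-f(y)|\le C\delta/\omega(y)$ at every site. Consequently,
$$|f(x)-1|\le C\delta,\qquad\sigma^{-2}\sum_{\mathcal O}(F-f)^2\le CR^d\delta^2h^{-2\alpha}.$$

It remains to bound $\|f\|_{\hat{\mathbb H}}^2=\sum_{y\in X_{J'}}(\hat U_yF)^2$. In the layers $j\le j_0$ we have $\hat U_y=U_y$. In a layer $j_0<j\le J'$, the nonzero terms lie in $CR^d$ balls of radius $r_j$. By Corollary 1, the sum of $(\hat U_yF-U_yF)^2$ over these terms is at most $CR^d\delta_0^2h^{-2\alpha}$. We use this for the $O(\log\rho)$ layers with $h_j\le\rho^{(d+1)/\alpha}h$.

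In each coarser layer there are at most $C\rho^d$ nonzero terms. By (F3), each is at most $C\rho^dh_j^{-2\alpha}$. These layers contribute at most $C\rho^{-2}h^{-2\alpha}$ in total. The inequalities of Minkowski and Bessel now give
$$\|f\|_{\hat{\mathbb H}}\le\|F\|_{\mathbb H}+CR^{d/2}\delta h^{-\alpha}.$$
With $\delta'=R^{-\kappa}+\sqrt\delta$, the second variational formula yields $\hat v(x)\ge(1-C\delta')v(x)$.

**Step 4: parts (a) and (b).** Use the coupled priors and the same errors $\varepsilon$ in both models. Realize $W$ as the error $Z-\mu$ for the data $Z+\sigma\varepsilon$, and $\hat W$ as the error $\hat Z-\hat\mu$ for the data $\hat Z+\sigma\varepsilon$. The errors of the local predictor $w$ are
$$E=\lambda Z-\sigma w\varepsilon,\qquad\hat E=\lambda\hat Z-\sigma w\varepsilon .$$
By (C.2) and (C.3), both have variance at most $(1+C\delta')v(x)$. By orthogonality of conditional expectations and Step 3,
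$$\mathbb E(E-W_x)^2=\mathrm{Var}E-v(x)\le C\delta'v(x),\qquad\mathbb E(\hat E-\hat W_x)^2=\mathrm{Var}\hat E-\hat v(x)\le C\delta'v(x).$$
Together with (C.3), this proves (a). The part of $\hat W_x-W_x$ that depends on $\varepsilon$ is independent of the rest. Up to sign, it is the random part of $\hat\mu(x)-\mu(x)$ under a fixed regression function. This proves (b).

**Step 5: part (c).** Let $\mathbf S$ be the Vecchia smoothing matrix on $\mathcal O$. For the data $Z+\sigma\varepsilon$,
$$\hat\mu-\mu=W-\hat W+(\mathbf I-\mathbf S)\Delta\qquad\text{on }\mathcal O .$$
The smoother solves a penalized least squares problem. Hence, for every $g$,
$$n\|(\mathbf I-\mathbf S)\Delta\|_n^2\le n\|\Delta-g\|_n^2+\sigma^2\|g\|_{\hat{\mathbb H}}^2 .$$
Let $g$ equal $\Delta$ on $X_J$ and have zero innovations at later sites. Corollary 1 gives $\mathbb E\|g\|_{\hat{\mathbb H}}^2\le C\delta^2h^{-d}$. The process $\Delta-g$ vanishes on $X_J$ and shares the later innovations of $\Delta$, so the proof of (B.10) applies to it. By (C.1), its standard deviation is at most $C\delta h^\alpha$ at each site. Thus $\mathbb E\|(\mathbf I-\mathbf S)\Delta\|_n^2\le C\delta^2h^{2\alpha}$, and (c) follows from (a). ∎

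### C.2 Two lemmas for a fixed number of neighbours

From here on, constants may depend on $\rho$. Let $I=J-q_1$, with a constant $q_1$ chosen below. For small $h$ we have $I\ge j_0$. Describe a function $f$ by the coordinates
$$z_y=h^{-\alpha}f(y)\ \ (y\in X_I),\qquad z_y=\hat U_yf\ \ (y\in\mathcal S\setminus X_I).$$
Partition $\Omega$ into dyadic cubes $Q$ of side $r_I$. Let $z_Q$ be the coordinates of the sites in $Q$, and put $|z|_*=\max_Q|z_Q|_2$. Let $\mathrm d(Q,Q')$ be the distance between the centres, divided by $r_I$.

Define $\mathbf Tz=\sigma^{-1}f|_{\mathcal O}$. The posterior precision matrix of $z$ is
$$\mathbf P=\mathbf P_*+\sum_{j\le I}\mathbf G_j,\qquad z^\top\mathbf P_*z=\sum_{y\notin X_I}z_y^2+|\mathbf Tz|_2^2,\qquad z^\top\mathbf G_jz=\sum_{y\in\mathcal N_j}(\hat U_yf)^2 .$$

**Lemma C.1.** *For a suitable $q_1$ and small $h$, the following hold.*

*(i) For every site $y\in Q$, we have $h^{-\alpha}|f(y)|+\max_{j\ge I}|f|_{j,y}\le C\max_{Q'}e^{-\mathrm d(Q,Q')}|z_{Q'}|_2$.*

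*(ii) The eigenvalues of $\mathbf P$ lie in $[c,C]$.*

*(iii) $|\mathbf P^{-1}g|_*\le C|g|_*$ for all $g$.*

*Proof.* Apply Theorem 2 at level $I$ with $\omega=\exp(-|\cdot-y|/r_I)$, and bound $|f|_{I,x}$ by (F3). With $C$ independent of $q_1$, we get
$$\max_{j\ge I}|f|_{j,y}\le C\max_{Q'}e^{-\mathrm d(Q,Q')}\big(2^{-q_1\alpha}|z_{Q'\cap X_I}|_2+|z_{Q'\setminus X_I}|_2\big).\tag{C.4}$$
Once $q_1$ is fixed, (i) follows from (C.4) and (C.1).

For $x\in X_I$, take the weights (F5) with $u=h$. They reproduce $\mathcal P$, so (C.1) at level $J$ bounds $h^{-\alpha}|f(x)-wf|$ by a multiple of the right side of (C.4). Moreover,
$$h^{-2\alpha}(wf)^2\le C\sigma^{-2}\sum_{\mathcal O\cap B(x,C_2h)}f^2 .$$
Each cube contains boundedly many points of $X_I$, and these balls have bounded overlap. Summing over $x\in X_I$ gives
$$|z_{X_I}|_2^2\le Cz^\top\mathbf P_*z+C2^{-2q_1\alpha}|z_{X_I}|_2^2 .$$
Fix $q_1$ so that the last term can be absorbed. Then $\mathbf P_*\succeq c\,\mathbf I$.

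By (i) and Condition 3, the $(Q,Q')$ block of $\mathbf T$ has norm at most $Ce^{-\mathrm d(Q,Q')}$. The blocks of $\mathbf P_*$ are therefore bounded by $Ce^{-\mathrm d(Q,Q')/2}$. The matrix $\mathbf G_j$ is supported on $X_j\times X_j$ and has boundedly many nonzero entries per row. By (F3), these entries are at most $C2^{-2\alpha(I-j)}$. They vanish when $\mathrm d(Q,Q')>C2^{I-j}$. Schur's test now gives (ii).

For (iii) we use exponential weights, following Combes and Thomas [1]. For an integer $q\ge1$, put $\mathbf P_1=\sum_{j\le I-q}\mathbf G_j$ and $\mathbf P_0=\mathbf P-\mathbf P_1\succeq c\,\mathbf I$. Fix a cube $Q_0$. Let $\mathbf D$ be the diagonal matrix with entry $\exp(-\epsilon2^{-q}\mathrm d(Q,Q_0))$ on $Q$.

For $\epsilon\le1/4$, Schur's test gives $\|\mathbf D\mathbf P_0\mathbf D^{-1}-\mathbf P_0\|\le C\epsilon$, uniformly in $q$. Fix $\epsilon$ so that this is at most $c/2$. If $\mathbf Pz=g$, then
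$$|z_{Q_0}|_2\le|\mathbf Dz|_2\le C|\mathbf Dg|_2+C|\mathbf D\mathbf P_1z|_2 .$$
The first term is at most $C2^{qd/2}|g|_*$. The vector $\mathbf P_1z$ has entries at most $C2^{-2\alpha q}|z|_*$, and it is supported on $X_{I-q}$. That set is so sparse that $\sum_{y\in X_{I-q}}\mathbf D_{yy}^2\le C$, uniformly in $q$. The second term is thus at most $C2^{-2\alpha q}|z|_*$. Maximize over $Q_0$, and fix $q$ large enough to absorb this term. ∎

Let $\bar f=\mathbb E\hat\mu$ under $f_0$. Let $f_1$ equal $f_0$ on $X_I$ and have zero innovations at later sites.

**Lemma C.2.** *Let $0<\beta\le\alpha+\eta$ and $\|f_0\|_{C^\beta}\le1$. Then $|u_yf_0|\le Ch_j^\beta$ at every site of level $j$. Moreover, $|f_1-f_0|+|\bar f-f_0|\le Ch^\beta$ on $\mathcal S$, and the coordinates $z$ of $\bar f-f_1$ satisfy $|z|_*\le Ch^{\beta-\alpha}$.*

*Proof.* For $y\in X_{j_0}$ the first claim is trivial, since $h_j\asymp1$. Otherwise $\mathrm{pa}(y)$ contains a set $\mathsf A$ that is norming at $(y,2C_1h_j)$. The difference between $u_y$ and the polynomial interpolation residual from $\mathsf A$ lives on $\mathrm{pa}(y)$ and has norm at most $Ch_j^\alpha$. Hence $|u_y|_1\le C$ by (F3). By Taylor's theorem, it suffices to show that $|u_yp|\le Ch_j^{\alpha+\eta}$ for $p\in\mathcal P$ with bounded coefficients.

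Let $\nu_k$, for $|k|\le l$, be the functionals on $\mathsf A$ that give the coefficients of the interpolating polynomial. By (F1) and (F2), they are bounded on $H^{t-\eta}$. Therefore $\|K*\nu_k\|_{H^{t+\eta}}\le C$. They are dual to cut-off monomials of bounded $\mathbb H$-norm, so their Gram matrix is bounded below.

It follows that the kriging interpolant $H$ of $p$ on $\mathsf A$ satisfies $\|H\|_{C^{\alpha+\eta}}\le C$. We have $u_yH=0$, because $\mathsf A\subset\mathrm{pa}(y)$. Also $p=p_{\mathsf A}H$, so $|p-H|\le Ch_j^{\alpha+\eta}$ on the support of $u_y$. This proves the first claim. In particular, $|\hat U_yf_0|\le Ch_j^{\beta-\alpha}$ for $y\in\mathcal N_j$.

Decompose $f_0-f_1$ according to the layer of its innovations. The part from layer $j>I$ vanishes on $X_{j-1}$. By Theorem 2 and (C.1), it is at most $Ch_j^\alpha h_j^{\beta-\alpha}$ everywhere. The part from the leaves is at most $Ch_L^\beta$. Summing gives $|f_0-f_1|\le Ch^\beta$.

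Let $z^1$ be the coordinates of $f_1$. The normal equations for $\bar f-f_1$ read
$$\mathbf Pz=-\sum_{j\le I}\mathbf G_jz^1+\sigma^{-1}\mathbf T^\top(f_0-f_1)|_{\mathcal O}.$$
The entries of $\mathbf G_jz^1$ are at most $Ch^\alpha h_j^{\beta-2\alpha}$. Since $\beta<2\alpha$, their sum over $j\le I$ is at most $Ch^{\beta-\alpha}$. The last term has $|\cdot|_*$-norm at most $Ch^{\beta-\alpha}$, by the decay of the blocks of $\mathbf T$. Parts (iii) and (i) of Lemma C.1 finish the proof. ∎

### C.3 Proof of Theorem 4

Write $\hat\mu=\bar f+G$, where $G$ is centred Gaussian with coordinates $\mathbf P^{-1}\mathbf T^\top\varepsilon$. Theorem 3 gives $\hat v\asymp h^{2\alpha}$.

**Parts (a) and (b).** The bias bound is Lemma C.2. Put $k_x=\mathrm{Cov}(\hat W_x,\hat W_\cdot)$. Then
$$\hat v(x)=k_x(x)=\|k_x\|_{\hat{\mathbb H}}^2+\sigma^{-2}\sum_{\mathcal O}k_x^2,\qquad\mathrm{Var}\,G_x=\sigma^{-2}\sum_{\mathcal O}k_x^2 .$$
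Take the weights (F5) with $u=\tau h$, for a constant $\tau\ge1$. Theorem 2 and (C.1) give $|f(x)-wf|\le C(\tau h)^\alpha\|f\|_{\hat{\mathbb H}}$ for every $f$. Applying this to $k_x$,
$$\hat v(x)\le C(\tau h)^\alpha\|k_x\|_{\hat{\mathbb H}}+C\tau^{-d/2}h^\alpha\sqrt{\hat v(x)} .$$
For $\tau$ large, the last term is at most $\hat v(x)/2$. Hence $\|k_x\|_{\hat{\mathbb H}}^2\ge c_1\hat v(x)$ for some $c_1>0$, and $\mathrm{Var}\,G_x\le(1-c_1)\hat v(x)$. This proves (a). Part (b) follows once the bias is at most $z_{1-\gamma/2}(1-\sqrt{1-c_1})\sqrt{\hat v(x)}$.

**Part (c).** Put $\ell=\sqrt{2d\log(1/h)}$ and fix a small $\epsilon>0$.

We first bound $\hat q$ from below. The covariance matrix of $(h^{-\alpha}\hat W_x)_{x\in X_I}$ is a principal submatrix of $\mathbf P^{-1}$, so its rows have bounded Euclidean norm. Each of these variables therefore has correlation above $\epsilon$ with at most $C\epsilon^{-2}$ others. We can thus select $c\epsilon^2h^{-d}$ of them with pairwise correlations at most $\epsilon$. Slepian's lemma gives $\hat q\ge(1-\epsilon)\ell$ for large $n$.

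Next we bound $G$ from above. Let $x,y$ be sites with $|x-y|\le\epsilon^2h$. Apply (C.1) at a level with $h_j\asymp\epsilon h$, which exists for large $n$. By Lemma C.1(i), the interpolating polynomial is at most $Ch^\alpha|z|_*$ on $B(x,h_j)$. Markov's inequality for polynomials then yields
$$|f(x)-f(y)|\le C\epsilon^{\alpha\wedge1}h^\alpha|z|_*.\tag{C.5}$$
Since $\mathbf P^{-1}$ is bounded, (C.5) also gives $|\sqrt{\hat v(x)}-\sqrt{\hat v(y)}|\le\mathrm{sd}(\hat W_x-\hat W_y)\le C\epsilon^{\alpha\wedge1}h^\alpha$.

By Lemma C.1(i) and Condition 3, $\mathbb E|(\mathbf T^\top\varepsilon)_Q|_2^2\le C$ for each cube. Gaussian concentration and a union bound give $|\mathbf T^\top\varepsilon|_*\le C\ell$ with probability tending to one. By Lemma C.1(iii), the coordinates of $G$ then satisfy $|z|_*\le C\ell$.

Choose $C_\epsilon h^{-d}$ sites that form an $\epsilon^2h$-net of $\mathcal S$. Use (a) and a union bound on the net, and (C.5) elsewhere. With probability tending to one,
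$$\max_{x\in\mathcal S}|G_x|/\sqrt{\hat v(x)}\le\big(\sqrt{1-c_1}+C\epsilon^{\alpha\wedge1}\big)\ell .$$
Fix $\epsilon$ so that this is smaller than $(1-\epsilon)\ell$ by a fixed multiple of $\ell$. The gap absorbs the bias under the hypothesis of (c). A union bound over $\mathcal S$ gives $\hat q\le C\sqrt{\log n}$, which bounds the width.

**Part (d).** The same union bound shows that $\max_{\mathcal S}|\hat W|$ and $\max_{\mathcal S}|G|$ are at most $Ch^\alpha\sqrt{\log n}$, with probability tending to one. Now add the bias. ∎

### C.4 Proof of Theorem 5

We return to the original units, and constants may depend on $\sigma$, $\beta$ and $M$. Let $\mathbf K_h$ be the prior covariance matrix of $s\hat Z$ on $\mathcal O$, divided by $\sigma^2$. It is proportional to $h^{-2\alpha-d}$. Put $\mathbf S_h=\mathbf K_h(\mathbf I+\mathbf K_h)^{-1}$. The estimator $\hat h$ minimizes
$$\mathcal L(h)=\log\det(\mathbf I+\mathbf K_h)+\sigma^{-2}Y^\top(\mathbf I-\mathbf S_h)Y-|\varepsilon|_2^2 .$$
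Its mean is $D_h+B_h$, where
$$D_h=\log\det(\mathbf I+\mathbf K_h)-\mathrm{tr}\,\mathbf S_h\ge\tfrac12\mathrm{tr}\,\mathbf S_h^2,\qquad B_h=\min_f\big\{n\sigma^{-2}\|f-f_0\|_n^2+s^{-2}\|f\|_{\hat{\mathbb H}}^2\big\}.$$
The minimum is attained at $\bar f$. The variance of $\mathcal L(h)$ equals $2\,\mathrm{tr}\,\mathbf S_h^2+4n\sigma^{-2}\|\bar f-f_0\|_n^2$, which is at most $4(D_h+B_h)$.

**Step 1: $D_h\asymp h^{-d}$.** Theorem 3 gives $\mathrm{tr}\,\mathbf S_h=\sigma^{-2}\sum_{\mathcal O}\hat v\asymp h^{-d}$ for $\underline h\le h\le\bar h$. The derivative of $\log\det(\mathbf I+\mathbf K_h)$ with respect to $\log h$ is $-(2\alpha+d)\,\mathrm{tr}\,\mathbf S_h$. At $\bar h$, the log-determinant is at most $\mathrm{tr}\,\mathbf K_{\bar h}\le C$, since $\hat Z$ has bounded variance by Theorem 2 and (C.1). Integration gives $D_h\le Ch^{-d}$.

For $\tau>1$, comparing eigenvalues gives
$$\mathrm{tr}\,\mathbf S_h^2\ge\mathrm{tr}\,\mathbf S_{\tau h}-\tau^{-2\alpha-d}\,\mathrm{tr}\,\mathbf S_h\ge(c\tau^{-d}-C\tau^{-2\alpha-d})h^{-d}.$$
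A large constant $\tau$ yields the lower bound.

**Step 2: $B_h\asymp nh^{2\beta}$.** Lemma C.2 gives $\|f_1-f_0\|_n\le Ch^\beta$ and $\|f_1\|_{\hat{\mathbb H}}^2\le Ch^{2\beta-2\alpha-d}$. Hence $B_h\le Cnh^{2\beta}$.

We need the lower bound only for $h\ge h_\beta:=n^{-1/(2\beta+d)}$. Since $\beta<\alpha$, Lemma C.2 gives $|\hat U_yf_1|\le Ch^{\beta-\alpha}$ at all sites. Apply Theorem 2 to $f_1$, and Lemmas C.1(i) and C.2 to $\bar f-f_1$. This shows that $|\bar f|_{j,y}\le Ch^{\beta-\alpha}$ for $j\ge I$, and the same bound holds for the innovations of $\bar f$ at the leaves.

Let $u=\epsilon h$ be dyadic, with $\epsilon$ a small constant. By (C.1), local interpolation of $\bar f$ gives $P\in\mathcal P_u$ with $|\bar f-P|\le C\epsilon^\alpha h^\beta$ on $\mathcal S$. On each cube of side $u$, the polynomial $P$ is within $Ch^\beta$ of a Taylor polynomial of $f_0$. So $f_0-P$ oscillates by at most $Ch^\beta\epsilon'^{\,\beta\wedge1}$ on dyadic subcubes of side $\epsilon'u$.

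For constant $\epsilon'$ and large $n$, each subcube contains at least $cn(\epsilon'u)^d$ design points. Since $f_0\in\Theta_\beta$, we obtain
$$\frac{(\epsilon h)^\beta}{M}\le\|f_0-P\|_{L_2}\le C\|f_0-\bar f\|_n+C\epsilon^\alpha h^\beta+C\epsilon'^{\,\beta\wedge1}h^\beta .$$
Choose $\epsilon$ small, using $\beta<\alpha$, and then choose $\epsilon'$ small. This gives $\|f_0-\bar f\|_n\ge ch^\beta$, and hence $B_h\ge cnh^{2\beta}$.

**Step 3: conclusion.** By Chebyshev's inequality, $\mathcal L(h)$ lies between $\frac12$ and $\frac32$ times its mean, except with probability at most $Ch^d$. The sum of these probabilities over the dyadic grid tends to zero.

On the remaining event, compare $\hat h$ with the grid point nearest to $h_\beta$. This gives $D_{\hat h}+B_{\hat h}\le Ch_\beta^{-d}$. Steps 1 and 2 then imply $ch_\beta\le\hat h\le Ch_\beta$.

Only boundedly many dyadic values lie in this range. For each of them $h^\beta\asymp\sigma_h$, so the hypothesis of Theorem 4(c) holds for large $n$. A union bound over these values proves both the coverage and the width claim, uniformly over $\Theta_\beta$. ∎
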